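\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{prob}{Problem}
\newtheorem*{conv}{Convention}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{Positive Ricci curvature on all $1$-connected $7$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed, smooth, $1$-connected $7$-manifold carries a metric of positive Ricci curvature. Nothing is assumed about its homology or its second Stiefel--Whitney class.
\end{abstract}

\section{Introduction}

Every closed $1$-connected $7$-manifold has a metric of positive scalar curvature \cite{GL80}. The surgery theorem behind this fact has no known analogue for Ricci curvature. This paper answers the following question.

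\begin{prob}
Which closed, smooth, $1$-connected $7$-manifolds carry a metric of positive Ricci curvature?
\end{prob}

Wraith found such metrics on all homotopy $7$-spheres \cite{Wra97}, and Crowley and Wraith on all $2$-connected $7$-manifolds \cite{CW17}. Wang treated the spin manifolds with the cohomology ring of $\mathbb{C}P^2\times S^3$ or $S^2\times S^5$ \cite{Wan18}. These proofs use a classification to exhibit the manifolds as boundaries of plumbings. Other families come from connected sums, twisted suspensions and circle bundles \cite{SY91,Bur20,Rei23,Rei24,Rei26}. Our main result is:

\begin{thm}\label{main}
Every closed, smooth, $1$-connected $7$-manifold admits a Riemannian metric with positive Ricci curvature.
\end{thm}

We use bordism in place of a classification. For a finitely generated abelian group $A$ and a homomorphism $w:A\to\Z_2$, let $\Omega_7(A,w)$ be the bordism group of the corresponding normal $2$-type (Subsection \ref{sec:bord}). Theorem \ref{main} will follow from:

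\begin{thm}\label{model}
Every class in $\Omega_7(A,w)$ contains a $1$-connected manifold $M_1$, with $H_2(M_1)\to A$ an isomorphism, such that surgery on any framed link of $3$-spheres in $M_1$ yields a manifold that admits positive Ricci curvature.
\end{thm}

Most of $M_1$ is a circle bundle over a $6$-manifold $V$, with the fibres over part of $\partial V$ collapsed. The remainder consists of standard pieces, over which the circle action need not extend. We show that positive Ricci curvature survives the removal from $V$ of submanifolds of codimension at least three. This lets us perform surgery on invariant $3$-spheres. The main difficulty is the torsion of $A$. If $A$ is free, then $\Omega_7(A,w)=0$ \cite{Kre18}. In general we must find generators of this group and combine them so that invariant spheres generate $\pi_3(M_1)$.

Several ideas come from earlier work. Lemma \ref{glue} is Perelman's gluing theorem \cite{Per97,BWW19}, and our ports play the role of his docking station. Lemma \ref{neck} is a version of a construction of Colding and Naber \cite{CN13}. Surgery on a circle fibre over a point goes back to \cite{And90,SY91}; see also \cite{Rei24}. Warping factors and weights are used to gain local flexibility in \cite{HNW23,RT24}. The passage from bordism to surgery follows Kreck \cite{Kre99}.

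Section \ref{sec:pre} collects general tools, and Section \ref{sec:weight} contains the curvature estimates. The standard pieces are built in Section \ref{sec:ex}. Section \ref{sec:gen} gives generators of the bordism group, and Section \ref{sec:proof} proves the two theorems.

\section{Preliminaries}\label{sec:pre}

\subsection{Gluing and fillings}

The sign of the second fundamental form $\II$ is chosen so that a Euclidean ball has $\II>0$. We include proofs of the next two lemmas because we need them in these particular forms.

\begin{lem}\label{glue}
Glue two compact Ricci-positive manifolds by an isometry of boundary components, and suppose that $J=\II_1+\II_2\geq0$. Then the metric can be smoothed near the seam, keeping $\Ric>0$. This works in compact families, and an already smooth metric is changed by an arbitrarily $C^2$-small amount.
\end{lem}

\begin{proof}
Write the metric as $dt^2+g_t$. Convolve in $t$ with a unimodal kernel $\delta$ supported in $[-\epsilon,\epsilon]$, and put $\lambda(t)=\int_{-\infty}^t\delta$. On this interval the new Ricci tensor is
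\[
\lambda\Ric_++(1-\lambda)\Ric_-+\delta\,(J+\tr J\,dt^2)+\lambda(1-\lambda)Q+o(1),
\]
where $Q$ is a linear combination of $J^2$, $(\tr J)J$ and $|J|^2dt^2$. Since $\lambda(1-\lambda)\leq2\epsilon\delta$, the third term dominates the fourth. Elsewhere the change is $C^2$-small and can be cut off.
\end{proof}

A \emph{class} on a closed manifold $Y$ is a path component of its space of Ricci-positive metrics. A \emph{good filling} of a class is a compact Ricci-positive manifold with boundary $Y$, with $\II\geq0$, and with boundary metric in the class. A small perturbation makes $\II>0$ without changing the boundary metric.

If the base and the fibre of a bundle are Ricci-positive, so are its connection metrics with small fibres, and their class does not depend on the connection. In particular, for $a,b\geq2$ the product class on $S^a\times S^b$ is preserved by all maps $(x,y)\mapsto(x,\alpha(x)y)$ with $\alpha:S^a\to SO(b+1)$.

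\begin{lem}\label{neck}
Let $g_\tau$, $0\leq\tau\leq1$, be a path of metrics on a closed connected $Y^d$. Suppose that $\lambda_\tau>0$, that $\lambda_\tau^d\vol(g_\tau)$ is constant, and that $\Ric(g_\tau)>(d-1)\lambda_\tau^2$. Let $N$ be Ricci-positive with boundary $(Y,g_0)$ and $\II>\lambda_0$, and let $\nu<\lambda_1$. By attaching a collar with strictly convex level sets and rescaling, we can give $N$ a Ricci-positive metric with boundary $(Y,g_1)$ and $\II>\nu$. The collar is invariant under any compact group preserving all the $g_\tau$.
\end{lem}

\begin{proof}
By Moser's theorem we may assume that the metrics $\hat g_\tau=\lambda_\tau^2g_\tau$ have the same volume form. On $1\leq r\leq e^T$ take
\[
dr^2+h(r)^2\hat g_{\tau(r)},\qquad \tau=T^{-1}\log r,\quad h(1)=1,\quad h'=1-\eta\tau .
\]
The radial component of $r^2\Ric$ is at least $\eta/T-O(T^{-2})$, and the mixed components are $O(T^{-1})$. The tangential part is at least a positive constant minus $O(T^{-1})$. Take $\eta$ small, then $T$ large, and apply Lemma \ref{glue}.
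\end{proof}

\subsection{Bordism}\label{sec:bord}

A \emph{marking} of an oriented manifold $M$ is a map $f:M\to K(A,2)$ together with a homotopy from $wf$ to $w_2(M)$. If $M$ is $1$-connected, this is just a homomorphism $f:H_2(M)\to A$ with $wf=w_2$. Let $\Omega_n(A)=\Omega_n(A,w)$ be the bordism group of marked manifolds. The group $\Omega_7(A)$ is finite, and it vanishes for free $A$ \cite[Theorem 6]{Kre18}. If $N_1,N_2,N_3$ have the same $1$-connected marked boundary, then
\begin{equation}\label{cut}
[N_1\cup-N_3]=[N_1\cup-N_2]+[N_2\cup-N_3].
\end{equation}

Whitehead's group $\Gamma(A)=H_4(K(A,2))$ is generated by elements $\gamma(a)$. We write $ab=\gamma(a+b)-\gamma(a)-\gamma(b)$, so that $aa=2\gamma(a)$. One has $\Gamma(A\oplus B)=\Gamma(A)\oplus(A\otimes B)\oplus\Gamma(B)$. The group $\Gamma(\Z_k)$ is cyclic, of order $k$ for odd $k$ and $2k$ for even $k$. For $1$-connected $M$ the sequence
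\begin{equation}\label{whitehead}
\Gamma(H_2(M))\longrightarrow\pi_3(M)\longrightarrow H_3(M)\longrightarrow0
\end{equation}
is exact, where $\gamma(a)$ goes to the composition of $a$ with the Hopf map.

\section{Weighted manifolds}\label{sec:weight}

Let $V$ be a compact manifold with corners, of dimension at most $6$. Its boundary is divided into an \emph{axis} $\partial_aV$ and finitely many disjoint connected \emph{faces}. Each face meets the axis along its nonempty boundary. The components of the axis are called \emph{regions}.

\begin{defn}
A \emph{weighted structure} on $V$ consists of a metric $g$ and a smooth function $u$, positive up to the boundary, such that:
\begin{enumerate}
\item $g$ is \emph{even}, that is, near a boundary point it is one half or one quarter of a smooth metric invariant under the reflections;
\item $g+u^2d\theta^2$ is Ricci-positive on $V\times S^1$, and on $U\times S^1$ for each face $U$.
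\end{enumerate}
A face $U$ with unit normal $\nu$ is a \emph{port} if $\Ric(U\times S^1)>5\max_U(\partial_\nu\log u)^2$. It is an \emph{even face} if $u$ is even across it. Two weighted structures are \emph{equivalent} if they are joined by a path of weighted structures.
\end{defn}

Ricci positivity of $g+u^2d\theta^2$ means that
\begin{equation}\label{static}
u\Ric_g-\nabla^2u>0,\qquad \Delta u<0 .
\end{equation}
These conditions are linear in $u$, so two structures with the same $g$ are equivalent.

\begin{conv}
The constructions of this section are given by formulas in distance functions, with parameters chosen sufficiently small in a stated order. They therefore work in compact families and preserve compact symmetry groups. They also commute with restriction to a face, since a face is the fixed set of a reflection. In particular their results are well defined up to equivalence. The proofs show that lower Ricci bounds and upper bounds for $|\partial_\nu\log u|$ deteriorate by arbitrarily little. So ports remain ports, and even faces remain even.
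\end{conv}

\subsection{The total space}

For $e\in H^2(V)$, let $M(V,e)$ be the circle bundle with Euler class $e$, with its fibres over the axis collapsed to points. Its boundary is the union of the closed manifolds $Y(U,e):=M(U,e|_U)$, where $U$ runs over the faces.

Suppose that $V$ is $1$-connected, and choose a \emph{main region} $R_0$. Comparison with the disc bundle gives an exact sequence
\begin{equation}\label{gysin}
H_2(V,\partial_aV)\longrightarrow H_3(M(V,e))\longrightarrow H_3(V),
\end{equation}
in which the first map takes preimages. It also gives a splitting
\begin{equation}\label{split}
H_2(M(V,e))=H_2(V)\oplus\bigoplus_{R\neq R_0}\Z z_R .
\end{equation}
Here $z_R$ is the sphere over an arc from $R_0$ to $R$, and $z_{R_0}=0$. A cycle in $R$ of class $a\in H_2(V)$ represents $a+e(a)z_R$. The class $w_2(M(V,e))$ equals $w_2(V)+e$ on $H_2(V)$ and vanishes on every $z_R$.

\begin{prop}\label{close}
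A weighted structure on a manifold $U$ without faces determines a class on $Y(U,e)$, which depends only on the equivalence class of the structure.

Let $V$ be weighted and $6$-dimensional, with ports $U_1,\dots,U_l$, and let $N_i$ be a good filling of $Y(U_i,e)$. If there are no other faces, then $M(V,e)\cup\bigcup N_i$ admits positive Ricci curvature. If there is exactly one other face $U_0$ and it is even, then this union is a good filling of $Y(U_0,e)$.
\end{prop}

\begin{proof}
Let $t$ be the distance to the axis, and write $g=dt^2+g_t$. Multiply $g_t$ by $1-\varphi(t)$, where $\varphi$ is supported in a collar, equals $Ct^2$ near $0$, and satisfies $|\varphi|,|\varphi'|\leq\epsilon$ and $\varphi''\geq-\epsilon$. Such a function exists for all $C$ and $\epsilon$. The Ricci tensor changes by $\varphi''$ times a nonnegative form, plus $O(\epsilon)$. For large $C$ we obtain $\nabla^2t\leq0$ near the axis, with $\Ric_g$ as large as we like there. We call this the \emph{collar deformation}.

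The function $\Psi=\sin(bt)/b$ now satisfies \eqref{static} near the axis. (If it did so already, the collar deformation may be omitted.) Let $\Phi$ be a regularized minimum on the positive quadrant: it is smooth, concave, nondecreasing and homogeneous of degree one, and $\Phi(x,y)=\min(x,y)$ unless $x/y\in[\frac12,2]$. For large $K$ put $u_K=\Phi(u/K,\Psi)$ near the axis and $u_K=u/K$ elsewhere. We have
\[
u_K=\Phi_1\,u/K+\Phi_2\Psi,\qquad
\nabla^2u_K\leq\Phi_1\nabla^2u/K+\Phi_2\nabla^2\Psi .
\]
Hence, if $C$ and $b$ are large, $g+u_K^2d\theta^2$ satisfies any given strict lower Ricci bound of the original structure, uniformly in $K$. Moreover $|\partial_\nu\log u_K|\leq|\partial_\nu\log u|$ on each face.

Replace $d\theta$ by a connection form that is even along the boundary, with curvature $\omega$. The result $g_K$ is a smooth metric on $M(V,e)$. The additional Ricci terms are $O(u_K)+O(|\iota_{\nabla u_K}\omega|)$. This is $O(1/K)$, because $\iota_{\partial_t}\omega=O(t)$. The first assertion follows.

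On a port, choose $\lambda_1>\max|\partial_\nu\log u|$ such that the boundary metrics $g_K$ have $\Ric>5\lambda_1^2$ for all $K\geq K_0$. Their volumes decrease to $0$. Join the boundary metric of $N_i$ to $g_{K_0}$ by a fixed Ricci-positive path, and continue to $g_K$. Define $\lambda_\tau$ along this path by the volume condition of Lemma \ref{neck}. For large $K$ it is arbitrarily small on the fixed part and at most $\lambda_1$ on the rest. Lemmas \ref{neck} and \ref{glue} now let us attach $N_i$. An even face gives a totally geodesic boundary component.
\end{proof}

\subsection{Drilling}

\begin{lem}\label{round}
Suppose that $(g,u)$ is a weighted structure, except that the axis consists of two parts meeting at right angles. Then $V$, with this corner rounded, has a weighted structure. On faces that miss the corner, the structure changes by an equivalence.
\end{lem}

\begin{proof}
A conformal change of $g$ of $C^2$-size $O(\eta)$ makes both parts strictly convex. A small level set of the regularized minimum of the two distance functions is then smooth and strictly convex. Take it as the new axis, with inward distance $t$.

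Add $\psi(t)J$ to $g+u^2d\theta^2$, where $J=2\II+\eta u^2d\theta^2$. Here $\psi$ is concave and supported in $[0,\epsilon]$, with $\psi'(0)=1$ and $|\psi'|\leq\epsilon|\psi''|$. The Ricci tensor gains $-\frac12\psi''(J+\tr J\,dt^2)$, which dominates the errors $O(|\psi|+|\psi'|)$. The axis is now totally geodesic. The odd part of $g$ is therefore $O(t^3)$, and a $C^2$-small change removes it.

On a face that misses the corner, $\epsilon$ can be chosen independently of $\eta$. Letting $\eta$ and the level tend to zero gives the equivalence.
\end{proof}

For example, if $U$ is weighted and has no faces, then $U\times[0,1]$ has a weighted structure whose only face is the even face $U\times0$. Take $g+dr^2$ and $u\cos(\delta r)$ with $\delta$ small, and round the corner.

\begin{prop}\label{drill}
Let $V$ be weighted, and let $\Delta\subset V$ be a compact neat submanifold of codimension $p+1\geq3$. Remove an open tubular neighbourhood of $\Delta$ and add its frontier to the axis. The result has a weighted structure. On each face $U$ it induces the structure obtained in the same way from $\Delta\cap U$.
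\end{prop}

We call this operation \emph{drilling}.

\begin{proof}
After an isotopy, $\Delta$ is invariant under the boundary reflections. Let $r$ be the distance to $\Delta$, let $\pi$ be the normal projection, and write $g=dr^2+g_r$. Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With small parameters $\beta,r_0,\eta,m$, chosen in this order, put
\[
F=1-\chi(r/r_0)\big((m/r)^{p-1}+\eta r^{1/4}\big),\qquad
\ell=1-\chi(r/r_0)\,\beta\eta r^{1/4}.
\]
The function $F$ has a simple zero $r_m\approx m$. On $r\geq r_m$ define $s$ by $ds=dr/\sqrt F$ and $s(r_m)=0$. Then $r$ is a smooth even function of $s$. Put $v_0(s)=\sqrt F$ and $v(s)=v_0\big(s+m^{3/2}\chi(s/m)\big)>0$. The new structure is
\[
g'=ds^2+g_r+(\ell^2-1)\pi^*g_\Delta,\qquad u'=uv .
\]

\emph{The flat model.} Suppose first that $g$ is Euclidean, $\Delta$ is linear, $u=1$ and $r\leq r_0$. With $\ell=1$ and weight $v_0$, the Ricci eigenvalue in the directions $s$ and $\theta$ is
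\[
-\tfrac12F''-\tfrac{p}{2r}F'=\tfrac{\eta}{8}(p-\tfrac34)\,r^{-7/4}.
\]
In the directions of $S^p$ it is
\[
(p-1)(1-F)r^{-2}-F'/r=\eta(p-\tfrac34)\,r^{-7/4}.
\]
The factor $\ell$ changes these by $O(\beta\eta r^{-7/4})$. Along $\Delta$ it produces the eigenvalue
\[
\tfrac14\beta\eta\, r^{-7/4}\big((p-\tfrac34)F+rF'+o(1)\big),\qquad rF'=(p-1)(1-F)+o(1),
\]
where $o(1)$ refers to $r_0\to0$. Only half of the term $rF'$ comes from the weight.

Now replace $v_0$ by $v$. On $s\leq m$ we have $0\leq v_s/v\leq (v_0)_s/v_0$. This decrease improves the eigenvalues for $S^p$ and $\theta$, and costs at most that half of $rF'$ along $\Delta$. All other changes are $O(m^{-3/2})$ and are confined to $s\leq2m$. So the model has $\Ric\geq c_0\eta r^{-7/4}$, with $c_0>0$ depending only on $\beta$ and the dimensions.

\emph{The errors.} After rescaling by $r$, the actual $g$ and $\log u$ differ from the flat data by $O(r)$, with derivatives. This contributes $O(1/r)$ to the Ricci tensor. On $s\leq2m$ there is a further error $O(|v_s/v|)=O(m^{-3/2})$. Hence there is $r_1>0$, independent of $m$, such that the Ricci tensor is as large as we like on $r\leq r_1$.

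On $r\geq r_1$ the structure converges smoothly, as $m\to0$, to the one with $m=0$. For the latter, on $r\leq r_0$, the Ricci tensor is the original one plus that of the model plus $O(\eta r^{-3/4})$. The model dominates this error. On $r\geq r_0$ the change is $O(\eta)$. Finally, if $\Delta$ meets the axis, apply Lemma \ref{round}.
\end{proof}

\begin{lem}\label{cyl}
Let $p\geq2$. A weighted structure on the round hemisphere $D^{p+1}$, drilled at its pole, is equivalent to the product $S^p\times[-1,1]$ with a strictly concave weight depending on the second factor.
\end{lem}

\begin{proof}
We may take $u=\exp(-\delta r^2)$. The drilled metric is $ds^2+h^2g_{S^p}$ with $h=\sin r$. Up to the first zero of $F'$, both $u$ and $v$ are concave in $s$, with $u$ decreasing and $v$ increasing. So $uv$ is strictly concave there, and it ends with a small negative slope. Beyond this zero $h$ is concave and nondecreasing. Any positive, decreasing, strictly concave continuation of $uv$ therefore satisfies \eqref{static}, and we use such a weight.

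Shrinking $S^p$ by a constant factor makes the Ricci curvature in its directions as large as we like and affects nothing else. Having done this, replace $h$ by $h^\lambda$ and let $\lambda$ go from $1$ to $0$. The inequalities in the directions $s$ and $\theta$ hold at both ends and are concave in $\lambda$.
\end{proof}

\subsection{Creating ports}

\begin{prop}\label{port}
Let $V$ be weighted, of dimension $p+1\geq3$. Remove a small half-ball centred at an interior point of the axis. The structure can be changed near this half-ball so that its frontier is a port whose metric is that of a round hemisphere.

The same holds for the base of an $SO(3)$-invariant warped product with fibre $S^2$, after shrinking $S^2$. The port is then the product of $S^2$ and a round hemisphere.
\end{prop}

\begin{proof}
On the unit hemisphere $S^p_+$ let $\phi$ be minus the squared distance to the pole, so that $\Delta\phi\leq-2$. Consider the metric $dr^2+h(r)^2g_{S^p_+}$ with weight $e^\psi$. Put $a=h'$, and let a dot denote $h\partial_r$. With $d,\nabla,\Delta$ taken on $S^p_+$, the components of $h^2\Ric$ are
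\begin{align*}
\text{radial:}&\quad -p\dot a-\ddot\psi+\dot\psi(a-\dot\psi),\\
\text{mixed:}&\quad -d\dot\psi+(a-\dot\psi)\,d\psi,\\
\text{tangential:}&\quad (p-1)(1-a^2)-\dot a-a\dot\psi-\nabla^2\psi-d\psi^2,\\
\text{circle:}&\quad -\ddot\psi-(p-1)a\dot\psi-\dot\psi^2-\Delta\psi-|d\psi|^2 .
\end{align*}
Choose $\beta$, $\delta$ and $\epsilon$ small, in this order.

\emph{Outer part.} Let $\sigma(r)=\sigma_0(r^\epsilon)$, where $\sigma_0$ is nonincreasing, $\sigma_0(x)=1$ for $x\leq1$, and $\sigma_0(x)=1/x$ for $x\geq2$. Put
\[
h(0)=0,\quad a=1-(1-\delta)\sigma,\quad \alpha=\beta a\sigma,\quad
\psi=\psi_0(r)+p\alpha\phi,\quad \dot\psi_0=\alpha .
\]
Up to errors $O(\epsilon\sigma)$, the radial component is $\alpha(a-\alpha)$ and the mixed one is $O(a\alpha)$. The tangential and circle components are at least $\sigma/2$ and $\alpha/2$. Since $a\alpha\leq\beta\sigma$, we get $\Ric\geq c_0\sigma/r^2$ with $c_0>0$. At infinity, $h/r-1$ and, after normalization, $\psi$ are $O(\sigma)$.

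\emph{Inner part.} At $r=\frac12$ we have $a=\delta$ and $\dot\psi=\beta\delta$. Discard $r<\frac12$, and continue inwards over one unit of the variable $\int dr/h$. In this variable let $a$ be concave, odd about the inner end, and equal to $\delta$ near the outer end. Thus $0\leq\delta-a\leq\dot a=O(\delta)$. Keep the angular part $p\beta\delta\phi$ of $\psi$, and put $\dot\psi=\beta\delta+(p+1)(\delta-a)$.

The radial component is $\dot a+\dot\psi(a-\dot\psi)\geq\beta\delta^2/2$, and the mixed one is $O(\delta^2)$. The other two are at least $\frac12$ and $\beta\delta$. So $\Ric>0$. The inner end is a round hemisphere across which the metric is even. There $h^2\Ric(S^p_+\times S^1)\geq\beta\delta$ and $h\,\partial_\nu\psi=O(\delta)$, so it is a port.

\emph{Insertion.} Scale this model by a small factor $m$. In polar coordinates on $V$, replace $dr^2+g_r$ by $dr^2+(h/r)^2g_r$ and $u$ by $ue^\psi$. On $m/2\leq r\leq m$ interpolate the original data to a flat metric and a constant weight, and attach the inner part. The Ricci tensor is the original one plus that of the model plus $O(\sigma/r)$. The model dominates the error on a fixed small ball. At the boundary of that ball the modification tends to zero smoothly as $m\to0$, so it can be cut off.

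For a warped product, make the radius of $S^2$ constant in the same interpolation. The errors are again $O(\sigma/r)$, and shrinking $S^2$ takes care of its own directions.
\end{proof}

\section{Examples: ports and their fillings}\label{sec:ex}

We say that a filling $N$ of $Y$ \emph{kills} certain classes if $N$ is $1$-connected, the maps $H_i(Y)\to H_i(N)$ are onto for $i=2,3$, and the given classes generate the kernel for $i=2$. Classes are written as in \eqref{split}.

\subsection{The Wu manifold}

View $S^3$ as the unit quaternions. In $S^3\times D^2$, collapse over $e^{i\vartheta}\in\partial D^2$ the cosets of the circle subgroup generated by $\cos(\vartheta/2)\,\mathbf i+\sin(\vartheta/2)\,\mathbf j$. The resulting closed $5$-manifold $\W$ is the union of $S^3\times D^2$ and a bundle over $S^1$. The fibre of this bundle is the punctured projective plane $\mathbb CP^2_0$, and the monodromy is $-1$ on $H_2$. Thus $\W$ is $1$-connected, $H_3(\W)=0$, and $w_2:H_2(\W)\to\Z_2$ is an isomorphism. It is the Wu manifold.

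Let $D_0\cong\mathbb CP^2_0\times I$ be the preimage of a half-disc along $\partial D^2$. Let $C_\alpha\cong S^3\times D^2$ be the preimages of finitely many interior discs, disjoint from each other and from the half-disc.

\begin{prop}\label{wu}
The manifold $V_0=\W\times[0,1]$ has a weighted structure whose faces are the ports $D_0\times0$ and $C_\alpha\times0$. The manifold $Y(C_\alpha,0)=S^3\times S^3$ has the product class. If $e=1$ on a generator of $H_2(D_0)$, then $Y(D_0,e)=S^2\times S^4$ has the product class, so $D^3\times S^4$ is a good filling that kills this generator.
\end{prop}

\begin{proof}
Give $S^2\times[0,1]$ the product metric and the weight $\cos r$, where $r\in[0,1]$. Create ports symmetrically with respect to the equator, one of them on the equator. Keep one half $Q=D^2\times[0,1]$, and let $t$ be the distance to $\partial D^2\times[0,1]$. Apply the collar deformation along $t=0$, multiplying $u^2$ by the same factor. Then $\nabla^2t\leq0$ and $\partial_tu\leq0$ for small $t$.

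Choose a principal connection on $S^3\times D^2$ that is flat near the ports and near $\partial D^2$, and for which the circle subgroups above are parallel. Give the fibres over $Q$ radius $\epsilon$. Near $t=0$ use the locally defined metric
\[
g_Q+\varphi(t)^2\sigma_3^2+\epsilon^2(\sigma_1^2+\sigma_2^2).
\]
Here the $\sigma_i$ are the standard forms on $S^3$, with $\sigma_3$ dual to the collapsed circle. We take $\varphi(t)=\epsilon\varphi_1(t/\epsilon)$, where $\varphi_1$ is concave, equals $\sin$ near $0$, and equals $1$ for large arguments.

The Ricci curvature along $S^3$ is positive of order $\epsilon^{-2}$. In the directions of $Q$ and of the weight circle, $\varphi$ contributes $-\nabla^2\varphi/\varphi\geq0$ and $-\varphi'\partial_tu/(\varphi u)\geq0$. The connection contributes $O(\epsilon)$. For small $\epsilon$ we obtain a weighted structure with the required ports. The face $C_\alpha$ is the product of $S^3$ and a round hemisphere, which gives its class.

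The face $D_0$ is a $D^3$-bundle over a round $S^2$, with totally geodesic fibres and a homogeneous connection. Enlarge the base, undo the collar deformation, and interpolate $\varphi$ linearly to the function that makes $D^3$ a round hemisphere. The signs above persist, so this is an equivalence. Consequently the class of $Y(D_0,e)$ contains connection metrics with small round fibres on the sphere bundle of $\mathcal O(\pm1)\oplus\mathcal O(\pm1)\oplus\mathbb R$ over $S^2$. This vector bundle is trivial.
\end{proof}

\subsection{Clasps}

Drill a flat $2$-disc through the pole of the round hemisphere $D^5$. The result is $S^2\times D^3$. Then drill $n$ spheres $S^2\times\mathrm{pt}$ to obtain the \emph{clasp}
\[
U_n=S^2\times(D^3\setminus n\text{ open balls}),\qquad n=1,2.
\]
Let $\tau$ be the class of the first factor and $\sigma_i$ that of the boundary of the $i$th ball. The outer region is the main one, and $z_i$ belongs to the $i$th inner region.

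\begin{prop}\label{clasp}
\begin{enumerate}
\item Let $r$ be one of $\tau,\sigma_1$. Suppose that $e(r)=2$ and that $e$ vanishes on the other. Then $Y(U_1,e)$ has a good filling that kills $r+z_1$.
\item With suitable orientations of the $\sigma_i$, the manifold $Y(U_2,0)$ has a good filling that kills $\sigma_1-z_2$ and $\sigma_2+z_1$.
\end{enumerate}
\end{prop}

\begin{proof}
First give $U_1=S^2\times S^2\times I$ a product metric with a strictly concave weight. Then $Y(U_1,e)$ is the product of $S^2$ and the Hirzebruch surface $F_2$, with a connection metric. Since $F_2$ is a trivial $SO(3)$-bundle, this is the product class on $(S^2)^3$. The section of $F_2$ with square zero is $r+z_1$, and a good filling $S^2\times S^2\times D^3$ kills it. If the two regions of such a face lie in regions $R,R'$ of a larger manifold, this class is $r+z_R+z_{R'}$.

Now consider the drilled structure on $S^2\times D^3$. It is an $SO(3)$-invariant warped product, and it is the even face of a warped product $S^2\times Q$ with $Q=D^3\times[0,1]$. Proposition \ref{port} creates ports in $Q$. Drill $S^2$ times an arc ending at the pole of such a port. After shrinking $S^2$, we may let the parameter $\beta$ of Proposition \ref{drill} tend to zero on this port. By Lemma \ref{cyl} the drilled port is then equivalent to the product $S^2\times S^2\times I$.

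For (1), create one port and drill an arc from its pole to the even face. The result is $U_1\times I$. Fill the port as above and apply Proposition \ref{close}.

For (2), create two ports and join their poles to the even face by two arcs. Drilling these arcs produces regions $R_1,R_2$. Create a third port on $R_1$, and drill an arc from its pole to $R_2$. What remains of $Q$ is the complement in $S^4$ of a connected graph. Its second homology has a basis $r_{01},r_{02},r_{12}$ of spheres in the three ports, and
\[
\sigma_1=r_{01}-r_{12},\qquad \sigma_2=r_{12}-r_{02}.
\]
Put $e(r_{ij})=2$ and $e(\tau)=0$, so that $e$ vanishes on the even face. Filling the ports imposes the independent relations $r_{ij}=-z_i-z_j$, where $z_0=0$. They give $\sigma_1=z_2$ and $\sigma_2=-z_1$. By \eqref{gysin} and the Mayer--Vietoris sequence, the resulting good filling has $H_3=0$.
\end{proof}

\subsection{Transfers}

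The next filling identifies torsion classes lying in different regions. It is what allows many bordism generators to share the same torsion.

Put $L_k=S^1\cup_ke^2$ for $k\geq2$, and $L_0=S^2$. Let $L\subset S^5$ be a PL embedded copy of $L_k$. The complement of a regular neighbourhood $N(L)$ is $1$-connected, with $H_3=0$. Its second homology is $\Z/k$, generated by a meridian.

Identify the hemisphere $D^5$ drilled at its pole with $S^4\times[-1,1]$, by Lemma \ref{cyl}. In one half $D^4\times[-1,1]$ place $L$, joined by an arc to the end $-1$. In the other half place the image of this set under the reflection of both factors. Drill the two sets simultaneously, cell by cell. The result $U_L$ is called a \emph{transfer}. It is the complement in $S^5$ of a split union of two copies of $L$. It has two regions and two meridians $\mu,\mu'$, where $\mu'$ is minus the image of $\mu$. Let $z$ be the class of the region that is not the main one.

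\begin{prop}\label{transfer}
If $e(\mu)=e(\mu')$, then $Y(U_L,e)$ has a good filling $N$ that kills $\mu+\mu'+e(\mu)z$. The group $H_3(N)$ is generated by preimages of relative $2$-cycles in $U_L$ with boundary in the main region.
\end{prop}

\begin{proof}
Let $K$ be the part of $Y(U_L,e)$ over the first half. Then $\partial K=S^3\times S^2$. Let $\iota$ be a rotation of $S^2$ by $\pi$ that exchanges the poles. With a symmetric weight, and a symmetric connection that is trivial near $\partial K$, we have an isometry $Y(U_L,e)=K\cup_\iota K$. The rotation $\iota$ reverses the circle action, which accounts for the sign in the definition of $\mu'$.

The metric on $\partial K$ is joined to the round product by a path of $\iota$-invariant Ricci-positive metrics. Make $\partial K$ strictly convex and attach the collar of Lemma \ref{neck} for this path. Cutting along the level sets of the collar gives a family of Ricci-positive metrics on $K$, with $\II\geq0$ and $\iota$-invariant boundary. At the end of the family, $\iota$ is joined to the identity through isometries of the boundary. Go through the family, rotate $\iota$ to the identity, and go back. By Lemma \ref{glue}, this identifies the class of $K\cup_\iota K$ with that of the double $K\cup K$.

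The double has the good filling $N=K\times I$. To see this, regard $\partial K$ as an axis and give $K$ the weight $1+\epsilon\phi$, where $\Delta\phi=-1$. The half $0\leq\theta\leq\pi$ of $M(K,0)$ is Ricci-positive and diffeomorphic to $K\times I$. Its boundary is totally geodesic, and it is the double of $K$ up to a collar deformation.

Each copy of $K$ is a deformation retract of $N$. The assertions on homology now follow from \eqref{split} and \eqref{gysin} for $K$.
\end{proof}

\section{Generators of the bordism group}\label{sec:gen}

Write $A=A_1\oplus A_2$ with $w(A_1)=0$. Here $A_2=0$ if $w=0$. Otherwise $A_2$ is generated by an element $c$ with $w(c)=1$, whose order is infinite or a power of $2$. Decompose $A_1$ into cyclic summands of infinite or prime power order.

The generators of the finite summands of $A_1$ are called \emph{threads}. If $A_2$ is finite and $2c\neq0$, then $2c$ is also a thread. The threads form a basis of the torsion subgroup of $\ker w$.

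\subsection{Blocks}

A \emph{bead} of order $k$ is a regular neighbourhood $P\subset\W\times(0,1)$ of an embedded Moore space $\Sigma L_k$. For even $k$, we can prescribe the value of $w_2$ on its $2$-sphere. Indeed, the double points of a generic map lie in the single $3$-cell and can be removed by coning \cite{PWZ61}.

There is an exact sequence $0\to H^3(P)\to H_2(\partial P)\to H_2(P)\to0$, with both outer groups $\Z_k$. The middle group has square order, so it has the form $G\oplus G$ \cite{Bar65}. Hence it is $\Z_k^2$ and the sequence splits. Let $\mu$ be the meridian of the $3$-cell; it generates $H^3(P)$.

Let $\Delta\subset P$ be a boundary connected sum of $m$ normal discs to the $3$-cell, or a trivial disc if $m=0$. Put $\sigma=\partial\Delta$, and let $\tau$ be a meridian of $\sigma$ in $\partial P$. Let $P^\circ$ and $N^\circ$ be the exteriors of $\Delta$ in $P$ and of $\sigma$ in $\partial P$. Then $H_2(N^\circ)$ is the pullback of $H_2(\partial P)\to H_2(P)\leftarrow H_2(P^\circ)$. So it equals $H^3(P)\oplus H_2(P^\circ)$, that is,
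\begin{equation}\label{bead}
H_2(N^\circ)=\langle\mu,y,\tau\mid k\mu=0,\ ky=m\tau\rangle,\qquad\sigma=m\mu .
\end{equation}

We use four configurations.
\begin{itemize}
\item[I.] One bead, with arbitrary $m$.
\item[II.] The boundary connected sum of a bead and a neighbourhood of a small unknotted $S^3$. Let $\mu_0$ be the meridian of this sphere, and choose $\Delta$ so that $\sigma=2\mu_0-\mu$. The same argument gives
\[
H_2(N^\circ)=\langle\mu,\mu_0,y,\tau\mid k\mu=0,\ ky=\tau,\ 2\tau=0\rangle .
\]
\item[III.] Two disjoint beads, each with $m=1$.
\item[IV.] A collar $P$ of $\W\times1$, with a trivial disc $\Delta$ along its inner boundary. Here $N^\circ$ lies in that boundary, and $H_2(N^\circ)=\Z_2y\oplus\Z\tau$.
\end{itemize}

In each case, enlarge the one or two discs $\Delta$ outside the pieces $P$ to a single $3$-disc $\Delta^+$. Its neighbourhood $\Delta^+\times D^3$ is the \emph{clasp ball}. The boundary of this ball contains a clasp $U_n=(\Delta^+\setminus\bigcup\Delta)\times S^2$. Let $E'$ be the union of this clasp and the one or two manifolds $N^\circ$.

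A \emph{block} $G$ is such a configuration, with a thread $x$ of order $k$ assigned to each bead of order $k$, together with a homomorphism $(f,e):H_2(E')\to A\oplus\Z$ satisfying
\[
wf+e=w_2(E'),\qquad f(\mu)=x\quad\text{for each bead}.
\]
We require $e(\tau)=2$ in types I and IV, $e(\mu_0)=1$ in type II, and $e=0$ in type III.

Regard $E'\times[0,1]$ as a manifold with the single face $U_n\times0$, and let its main region be the one containing $E'\times1$. Define
\[
M(G)=M(E'\times[0,1],e)\cup(\text{the filling of Proposition \ref{clasp}}).
\]
The relations imposed by the filling determine the values $f(z_i)\in\ker w$. So $f$ marks $M(G)$.

\begin{thm}\label{gen}
Every element of $\Omega_7(A)$ is a sum of classes $[M(G)]$, with at most one block of type IV. Moreover, $\Omega_7(\Z\oplus\Z_k,0)=0$ for every prime power $k$.
\end{thm}

\subsection{Removing one relation}

Let $A=A'\oplus\langle x\rangle$, where $x$ has prime power order $k$. Put
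\[
\tilde A=A'\oplus\Z\tilde x,\qquad \Pi=(\tilde A\oplus\Z\rho)/(2\rho-k\tilde x).
\]
Define $v:\Pi\to\Z_2$ by $v=w$ on $\tilde A$ and $v(\rho)=1$.

Let $M$ be a closed marked $7$-manifold. The obstruction to lifting its marking to $\tilde A$ lies in $H^3(M;\Z)$. By Thom \cite{Tho54} it is dual to a closed oriented submanifold $X^4$, with normal bundle $\xi$. On $M\setminus X$ there is a lift $\tilde f$ that takes the value $k\tilde x$ on the meridians of $X$. By adding copies of $\pm\mathbb CP^2$ embedded in balls, we arrange that $\sign X=0$.

Let $e_v$ be the vertical Euler class of $\pi:S(\xi)\to X$. There is a unique $F\in H^2(X;\Pi)$ with
\begin{equation}\label{F}
\tilde f|_{S(\xi)}=\pi^*F+e_v\,\rho .
\end{equation}
It reduces to $w_2(\xi)$ modulo $\tilde A$, and $vF=w_2(X)$. Put $q=F_*[X]\in\Gamma(\Pi)$. We do not need $q$ to be independent of the choices, only that it is additive under disjoint union.

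\begin{lem}\label{lift}
We have $p_1(\xi)=0$, and the Pontryagin product $k\tilde x\cdot q$ vanishes in $H_6(K(\Pi,2))$. If $q=0$, then $[M]$ comes from $\Omega_7(\tilde A)$.
\end{lem}

\begin{proof}
The manifold $S(\xi)$ bounds over $\tilde A$. Pushing forward the dual of its first Pontryagin class gives $(p_1(X)+p_1(\xi))\,2\rho=0$, so $p_1(\xi)=0$. To compute the image of its fundamental class, we may replace $(X,\xi,F)$ by a bordant triple with $X$ $1$-connected. Since $\pi_*e_v=2$, $\pi_*e_v^2=0$ and $\pi_*e_v^3=2p_1(\xi)=0$, this image is $2\rho\cdot q=k\tilde x\cdot q$. So the latter vanishes.

Next, we claim that the signature and the fundamental class detect $\Omega_4(\Pi,v)$. Use the Atiyah--Hirzebruch spectral sequence for twisted spin bordism, in which $d_2$ is dual to $Sq^2+v$. The group $E^3_{2,2}$ is dual to the kernel of this operator on $H^2(K(\Pi,2);\Z_2)$, and this kernel is $\{0,v\}$.

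The group $E^3_{3,1}$ is dual to the group of classes in $H^3(K(\Pi,2);\Z_2)$ whose image under $Sq^2+v$ vanishes on integral homology. Decompose $\Pi$ into cyclic groups so that $v$ is supported on one of them. Take a summand of order $2^j$, with generator $a$ and Bockstein class $b$. On the generator of $H_5(K(\Z_{2^j},2))=\Z_2$, the class $Sq^2b+vb$ takes the value $1+2^{j-1}v(a)$. Hence the only possible nonzero class is $Sq^1v$.

Both groups therefore inject into the corresponding groups for $(\Z_2,\mathrm{id})$. Those survive to $E^\infty$, because the Wu manifold represents the generator of $H_5(K(\Z_2,2))$. Since $\Omega_4(\Z_2,\mathrm{id})=\Omega_4^{SO}$ is detected by the signature, the claim follows.

The classifying space for triples $(X,\xi,F)$ fibres over that for $(\Pi,v)$, with fibre $BSpin(3)$. So the kernel of the map on $\Omega_4$ is generated by a bundle over $S^4$ with $p_1\neq0$. If $q=0$, our triple therefore bounds. Replace the neighbourhood of $X$ in $M$ by the sphere bundle over a null-bordism. The result is bordant to $M$, and \eqref{F} marks it by $\tilde A$.
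\end{proof}

Suppose that $k$ is even. Then $\Pi=\tilde A\oplus\Z_2\omega$ with $\omega=\rho-\frac k2\tilde x$. Let $\lambda\in\Gamma(\tilde A)$ be the projection of $q$. By the lemma and the K\"unneth formula,
\begin{equation}\label{lambda}
\lambda=\lambda'+\tilde xb,\qquad \lambda'\in\Gamma(A'),\quad b\in A',\quad k\lambda'=0,\quad 2kb=0 .
\end{equation}
The Pontryagin squares of $w_2(\xi)$ and $w_2(X)$ are $p_1(\xi)$ and $\sign X$ modulo $4$, so both vanish. By the Wu formula, so does that of their sum. Consequently:
\begin{itemize}
\item[(a)] The coefficient of $\gamma(\omega)$ in $q$ is zero.
\item[(b)] If $x\in A_1$, the coefficient of $\gamma(c)$ in $\lambda$ is divisible by $4$.
\item[(c)] If $x\in A_1$, then $\lambda=0$ implies $q=0$. Indeed, the Wu relations $a\,w_2(\xi)=a^2+aw$, for $a:\tilde A\to\Z_2$, determine the component of $q$ in $\tilde A\otimes\omega$.
\end{itemize}

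Suppose that $k$ is odd. Then $\Omega_7(A')\to\Omega_7(A)$ is an isomorphism at the prime $2$, so the cokernel of $\Omega_7(\tilde A)\to\Omega_7(A)$ has odd order. In looking for generators of this cokernel we may replace $M$ by $8M$. Then $\lambda:=q$ has the form \eqref{lambda}, with $kb=0$.

\subsection{Proof of Theorem \ref{gen}}

We first compute $\lambda$ for certain blocks containing a bead with thread $x\in A_1$. Let $S\subset N^\circ$ be a sphere representing $y$. By \eqref{bead}, or its analogue in type II, the punctured $3$-cell of the bead lifts to a chain in $N^\circ$ with boundary $kS-m\tau$. Intersection with this chain is a class $\zeta\in H^2(N^\circ\setminus S;\Z)$. It takes the value $\pm k$ on the meridian of $S$ and $0$ on $\tau$. With the right sign, its reduction modulo $k$ is $1$ on $\mu$ and $0$ on $\mu_0$. In type III we extend it by zero over the second bead.

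We use markings $f=f_0+\zeta x$, where $f_0:H_2(E')\to\tilde A$ satisfies $f_0(\mu)=0$ and $f_0(y)\in A'$. The class $f_0+\zeta\tilde x$ gives a lift to $\tilde A$ away from the $S^2$-bundle $X$ over $S$. The relations of the filling determine the value $\tilde z\in\tilde A$ of this lift on the fibre of $X$.

The square of $\zeta$ evaluates to zero on $\partial N^\circ$, since $\zeta(\tau)=0$. Hence it also evaluates to zero on the normal sphere bundle of $S$. By \eqref{F}, this says that $F(S)$ has no $\tilde x$-component. The intersection form of $X$ now gives
\[
\pm\lambda=\tilde z\,f_0(y)+e(y)\gamma(\tilde z).
\]
In the following table, $b,b',t\in A'$ and $w(t)=0$. The element $z$ is either $\tilde x$ or an element of $A'\cap\ker w$. In the third row the second bead has a thread $x'\neq x$ of order $k'$, and its class $y$ is sent to $(b',0)$. The last three rows are used only for even $k$ and $k'$. We choose the embeddings of the beads so that $wf+e=w_2$.
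\[
\begin{array}{c|c|c|c|c}
\text{type}&(f_0,e)(y)&\text{other values of }(f_0,e)&\text{condition}&\pm\lambda\\ \hline
\text{I},\ m=0&(b,0)&\tau\mapsto(-z,2)&kb=0&zb\\
\text{I},\ m=k/2&(0,1)&\tau\mapsto(-t,2)&(k/2)t=0&\gamma(t)\\
\text{III}&(b,0)&\tau\mapsto(kb,0)&kb=k'b'&x'b\\
\text{II}&(b,0)&\tau\mapsto(kb,0),\ \mu_0\mapsto(c,1)&2kb=0&(\tilde x-2c)b
\end{array}
\]

Now let $x\in A_1$ be a thread of maximal order $k$ among the threads of $A_1$ belonging to its prime. We check that the table generates all elements \eqref{lambda} allowed by (b).

For odd $k$ the first row suffices. For even $k$, the possible $\lambda'$ are generated by the following elements, where $t\neq x$ runs over the $2$-primary threads of $A_1$. Note that $kt=0$.
\begin{itemize}
\item The products of $t$ with generators of $A_1\cap A'$, including $tt$. These occur in the first row.
\item The products $ab$, where $a$ is a generator of $A_1$ of infinite order, $b\in A_2$ and $kb=0$. These also occur in the first row.
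\item The elements $\gamma(t)$, where $t$ has order less than $k$. These occur in the second row.
\item The products $tc$. These occur in the third row, with $x'=t$.
\item The elements $4j\gamma(c)=(2c)(jc)$ that are killed by $k$. If such an element is nonzero, then $2c$ is a thread whose order divides $kj$. So it occurs in the third row, with $x'=2c$.
\end{itemize}
The first row also gives $\tilde xb$ when $kb=0$. The only remaining case is $b\in A_2$ with $2kb=0$. It is covered by the fourth row, since $(2c)b$ appears in the list above.

By Lemma \ref{lift}, the group $\Omega_7(A)$ is generated by blocks and the image of $\Omega_7(\tilde A)$. Blocks for $\tilde A$ are also blocks for $A$, and no negative coefficients are needed because the groups are finite. So by induction we may assume that $A_1$ is free. For $A=\Z\oplus\Z_k$ and $w=0$, formula \eqref{lambda} forces $\lambda=0$. This proves the second assertion.

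If $A$ is now free, we are done. Otherwise take $x=c$ and $A'=A_1$, so that $\Omega_7(\tilde A)=0$. The element $q$ is torsion, so by (a) it equals $\omega b$ for some $b\in\tilde A/2$. The Wu formula gives
\[
a(\omega)v(b)+a(b)v(\omega)=0\qquad\text{for all }a:\Pi\to\Z_2,
\]
and $v(\omega)=1+k/2$. If $k\geq4$, then $b=0$ and $[M]=0$. If $k=2$, then $w(b)=0$, so we may take $b\in A_1$. Consider the block of type IV with $y\mapsto(c,0)$ and $\tau\mapsto(-b,2)$. The sphere $S$ representing $y$ has nontrivial normal bundle, and the computation above gives $F(S)=\omega$. So this block has $q=\omega b$, and it is bordant to $M$. \qed

\section{Proof of Theorems \ref{main} and \ref{model}}\label{sec:proof}

\subsection{Construction of $M_1$}

Write the given bordism class as $\sum[M(G)]$ by Theorem \ref{gen}. Stack the blocks in disjoint slices of $V_0=\W\times[0,1]$, with the block of type IV, if there is one, on top.

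Choose $a_1,\dots,a_l\in A$, with $l\geq1$, such that the $\gamma(a_i)$ generate $\Gamma(A)$. In $\W\times0$ take disjoint copies $D_0,\dots,D_l$ of $\mathbb CP^2_0\times I$, lying over half-discs. For $i\geq1$ choose a face $C_i\cong S^3\times D^2$ inside $D_i$.

Each bead contains a ball around each of its two suspension points, and the Moore space meets the boundary of this ball in a copy $L$ of $L_k$. In type II take also a ball around a point of the small $S^3$, with $L=S^2$. Enlarge each of these balls outside the bead, by a boundary connected sum with a ball carrying a second copy $L'$ of $L$. We choose $L'$ so that the boundary of the enlarged ball contains a transfer $U_L$.

Join every clasp ball and every transfer ball to $\W\times0$ by a thin tube, attached along $\partial\Delta^+\times D^3$ or $N(L')$ respectively. If there is no block of type IV, also join $\W\times1$ to $\W\times0$ by a tube. Let $V'$ be the closure of the complement of all the pieces $P$, balls and tubes. It is $1$-connected, and duality in $V_0$ gives
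\begin{equation}\label{Vprime}
H_3(V')=0,\qquad 0\to\bigoplus_{\text{beads}}H^3(P)\to H_2(V')\xrightarrow{w_2}\Z_2\to0 .
\end{equation}

Write $\partial V'=E\cup R$. Here $E$ consists of the $D_i$ and of the manifolds $E'$, each with a copy of $S^5\setminus N(L')$ summed in at every transfer. The manifold $R$ is a connected sum of the $N(L')$ and of $1$-connected manifolds.

Let $\hat A=A\oplus\Z$, and let $\hat A_0$ be the kernel of $(a,n)\mapsto w(a)+n\in\Z_2$. The torsion subgroup of $\hat A_0$ has the threads as a basis. Define $(f,e):H_2(E)\to\hat A$ as follows.
\begin{itemize}
\item On $E'$ it is given by the block.
\item On the meridian $\mu'$ of $L'$ it is determined by $e(\mu')=e(\mu)$ and the relation of Proposition \ref{transfer}.
\item It sends the generator of $H_2(D_0)$ to $(0,1)$, and that of $H_2(D_i)$ to $(a_i,1+w(a_i))$.
\end{itemize}
This is a lift of $w_2(V')|_E$ to $\hat A$. The obstruction to extending it is a class
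\[
o\in H^3(V',E;\hat A_0)\cong H_3(V',R;\hat A_0).
\]

We represent $o$ by a $3$-complex $\Lambda$ of a special shape. For each thread $x$, order its beads and the two transfers of each bead. Take a cone on the first copy $L'\cong L_k$ and a cone on the last one. Between consecutive beads take a cylinder $L_k\times I$ joining the adjacent copies. If $x$ has no beads, take $\Sigma L_k$. For each free generator of $\hat A_0$ take $S^3$. Give each piece the corresponding generator of $\hat A_0$ as its coefficient.

The pieces can be mapped to $V'$, since every $L'$ lies in a ball in $\partial V'$. By Alexander duality in that ball, the component of $\partial o$ in $H_2(L';\hat A_0)$ is $\pm x[L']$. So the ends can be oriented to make $\partial(o-[\Lambda])$ lie in the image of $\pi_2(R)\otimes\hat A_0$.

Since $V'$ is $1$-connected, each coordinate of $o-[\Lambda]$ is then represented by a map of a once-punctured $\Sigma L_k$, or $S^3$, whose boundary sphere goes to $R$. We add this map to a cone or closed piece by means of the pinch map. Now $[\Lambda]=o$, and one piece for each generator is punctured.

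In general position, $\partial\Lambda$ is embedded in $R$, and $\Lambda$ has only isolated interior double points. These do not affect cohomology in degrees $2$ and $3$. Thus $H^2(\Lambda,\partial\Lambda)=0$, and $H^3(\Lambda,\partial\Lambda)$ has one cyclic summand for each piece.

Let $V$ be the exterior of $\Lambda$ in $V'$. It is $1$-connected, and
\begin{equation}\label{V}
H_3(V)=0,\qquad 0\to H^3(\Lambda,\partial\Lambda)\to H_2(V)\to H_2(V')\to0 .
\end{equation}
Since $[\Lambda]=o$, the lift $(f,e)$ extends to $V$, and it sends the meridian of each piece to the coefficient of that piece.

The faces of $V$ are $D_0$, the $C_i$, the clasps and the transfers. There is one region for each piece $P$, and a main region $R_0$ containing the rest of the axis. Define $M_1$ by attaching the following fillings to $M(V,e)$:
\begin{itemize}
\item $D^3\times S^4$ at $D_0$;
\item at $C_i$, the manifold $D^4\times S^3$ lying over a $4$-handle attached to $V$ along $C_i$;
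\item the fillings of Propositions \ref{clasp} and \ref{transfer} at the clasps and transfers.
\end{itemize}

\begin{lem}\label{geom}
The manifold $V$ has a weighted structure in which all faces are ports and all these fillings are good. Any number of further ports $C_\alpha\subset D_1$, with the product class, may be added.
\end{lem}

\begin{proof}
Start from Proposition \ref{wu}. Removing a ball together with its tube amounts to removing a half-ball at the boundary, which we do by Proposition \ref{port}.

Consider a piece $P$ with its balls removed. It is $2$-connected relative to its frontier in $V'$. Indeed, its spine and $\Delta$ have codimension three, and the meridian $\tau$ of $\Delta$ lies in the frontier. (In type IV the piece is a collar and only $\Delta$ matters.) Wall's theorem \cite{Wal71} says that an $n$-dimensional cobordism that is $r$-connected relative to one end, with $r\leq n-4$, needs no handles of index at most $r$ on that end. Seen from the other side, the piece therefore has only handles of index at most $3$. The same holds for the neighbourhood of $\Lambda$.

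So we can remove everything else by Proposition \ref{drill}. First drill, cell by cell, copies of the sets defining the clasps and transfers, pushed slightly inwards from the hemispheres. Next drill the cores of the handles just described, and the tube to $\W\times1$ if there is one. Finally drill the products with the collar interval of the submanifolds defining the clasps and transfers, in the order used in Section \ref{sec:ex}. These faces receive the structures of that section, and the other faces change only by equivalences.
\end{proof}

\subsection{The topology of $M_1$}

\begin{lem}\label{top}
The manifold $M_1$ is $1$-connected, and $f$ induces a marking that is an isomorphism $H_2(M_1)\to A$. Every element of $\pi_3(M_1)$ is represented by the preimage of a neatly embedded $2$-disc in $V$ with boundary in $R_0$.
\end{lem}

\begin{proof}
All pieces are $1$-connected, and hence so is $M_1$. By \eqref{Vprime} and \eqref{V}, the kernel of $w_2$ on $H_2(V)$ is the direct sum of the cyclic groups generated by the meridians of the pieces of $\Lambda$, the classes $\mu$, and the classes $\mu_0$. Linking numbers with the small $3$-spheres give a splitting
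\[
H_2(V)=H'\oplus\bigoplus\Z\mu_0 .
\]
The summand $H'$ contains the other meridians just listed and the generator of $H_2(D_0)$. It also contains the classes $\tau$ and $\mu'$, since these vanish in $V'$.

Along a thread, the pieces of $\Lambda$ and the beads alternate in a chain. The relations $\mu+\mu'$ of the transfers identify consecutive meridians. So these relations are independent, and $(f,e)$ maps the quotient of $H'$ by them isomorphically onto $\hat A$.

The other relations coming from blocks are
\[
\tau+z\ \ (\text{I, IV}),\qquad
2\mu_0-\mu+z,\ \ \mu_0+\mu'+z\ \ (\text{II}),\qquad
\sigma_1-z_2,\ \ \sigma_2+z_1\ \ (\text{III}).
\]
They eliminate exactly the free generators $z$ and $\mu_0$. Finally, the filling at $D_0$ kills $(0,1)\in\hat A$. Hence the direct sum of the kernels of all the fillings injects into $H_2(M(V,e))$, with cokernel $A$. We have $wf=w_2(M_1)$, because $wf=w_2(V)+e$ on $H_2(V)$ and $wf(z)=0$.

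By this injectivity and the Mayer--Vietoris sequence, $H_3(M(V,e))\to H_3(M_1)$ is onto. By \eqref{gysin} and \eqref{V}, so is $H_2(V,\partial_aV)\to H_3(M_1)$. The first homology of a region other than $R_0$ is generated by a loop lying in a transfer. So $H_2(V,\partial_aV)$ is generated by $H_2(V,R_0)$ and by relative cycles in transfers. Proposition \ref{transfer} now shows that $H_2(V,R_0)\to H_3(M_1)$ is onto.

The core sphere of $C_i$ is the boundary of $\mathbb CP^2_0$, so it represents $\pm\gamma(a_i)$. It bounds a disc in $M_1$. Hence $\pi_3(M_1)=H_3(M_1)$ by \eqref{whitehead}. By the relative Hurewicz theorem and general position, every class in $H_2(V,R_0)$ is represented by an embedded disc.
\end{proof}

\begin{lem}\label{class}
$[M_1]=\sum[M(G)]$ in $\Omega_7(A)$.
\end{lem}

\begin{proof}
A transfer is the connected sum of $S^5\setminus N(L)$ and $S^5\setminus N(L')$. Attach a $5$-handle to $V$ along the separating $S^4$, and count the new boundary as part of the axis. This gives a second filling of $Y(U_L,e)$, over which the marking extends. The union of the two fillings has second homology $\Z^2$, or is spin with second homology $\Z\oplus\Z_k$. It bounds in both cases, by \cite{Kre18} and Theorem \ref{gen}. By \eqref{cut} we may therefore use the second filling. We also absorb the $4$-handles at the $C_i$ into $V$.

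Now the manifolds $E'$ and $D_0$ lie in $\partial V$, each with connected boundary in the main region. Cut off their collars, and cap both sides of each cut with the disc bundle of Euler class $e$. By \eqref{cut}, $M_1$ is bordant to the union of the resulting closed manifolds.

The collars of the $E'$ give the $M(G)$. The collar of $D_0$ gives a $2$-connected manifold, which bounds. What remains is the boundary of the disc bundle over $V$. Its marking extends over that bundle, since $\partial V$ is connected.
\end{proof}

\subsection{Surgery on links}

\begin{proof}[Proof of Theorem \ref{model}]
By Lemmas \ref{top} and \ref{class}, it remains to consider a framed link $(\kappa_i)$ of $3$-spheres in $M_1$. Choose disjoint discs $\Delta_i\subset V$, with boundaries in $R_0$, whose preimages $b_i$ are homotopic to the $\kappa_i$. Drilling $\Delta_i$ has the effect of a surgery on $b_i$, with the framing pulled back from $\Delta_i$.

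Join $b_i$ to $\kappa_i$ by an embedded cylinder in $M_1\times I$; this is possible because $M_1$ is $1$-connected. The cylinders have intersection numbers $n_{ij}$ for $i\neq j$, and the framings at their two ends differ by elements $\alpha_i\in\pi_3(SO(4))$. If all these invariants vanish, the Whitney trick gives a framed concordance. The two surgered manifolds are then $h$-cobordant, and hence diffeomorphic.

To make the invariants vanish, add ports $C_\alpha$ close to $C_1$, as in Lemma \ref{geom}. Their core spheres bound disjoint $4$-discs in $M_1$, parallel to the core of the $4$-handle at $C_1$ and disjoint from the $b_i$. So they form a split unlink. Since $Y(C_\alpha,0)$ has the product class, surgery on such a sphere with any framing is given by a good filling.

Use one of the four Hopf framings, which are given by left or right quaternion multiplication and their inverses. The surgery then replaces $M_1$ by $M_1\#S^7=M_1$. It turns parallel meridians of the sphere into fibres of a Hopf fibration of the summand $S^7$. Any two of these fibres have linking number $\pm1$, and each has a Hopf framing. By symmetry all four Hopf framings occur, and they generate $\pi_3(SO(4))$.

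The meridians are preimages of small disjoint discs in $V$ whose boundaries encircle $C_\alpha$ in $R_0$. Taking the boundary connected sum of $\Delta_i$ with such a disc therefore replaces $b_i$ by its band sum with a Hopf fibre. Using one port for two indices $i,j$, we change $n_{ij}$ by either sign, and also change $\alpha_i$ and $\alpha_j$. Using one port for a single index $i$, we change only $\alpha_i$, by any Hopf class. So finitely many ports suffice to cancel first the $n_{ij}$ and then the $\alpha_i$.

Drill the modified discs by Proposition \ref{drill}, and fill all the ports. The resulting manifold is diffeomorphic to the result of surgery on $(\kappa_i)$. By Proposition \ref{close} it admits positive Ricci curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be closed and $1$-connected, and put $A=H_2(M)$ and $w=w_2(M)$. Let $M_1$ be given by Theorem \ref{model} for the class $[M]$, and let $W$ be a marked bordism from $M_1$ to $M$.

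The classifying space $B$ of markings is $1$-connected, with $\pi_2(B)=A$ and $\pi_3(B)=0$. Surgery below the middle dimension makes $W\to B$ $4$-connected \cite[Proposition 4]{Kre99}. Then $(W,M_1)$ and $(W,M)$ are both $3$-connected, so $W$ has a handle decomposition with $4$-handles only. Thus $M$ is obtained from $M_1$ by surgery on a framed link of $3$-spheres, and Theorem \ref{model} applies.
\end{proof}

\end{document}
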